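\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm i}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\bU}{\mathbf U}
\newcommand{\cK}{\mathcal K}
\newcommand{\Ru}{\mathscr R}
\newcommand{\ua}{u_{\mathrm{app}}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
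\DeclareMathOperator{\Lip}{Lip}

\title[Lagrangian controllability with no-slip walls]{Quadratic Runge approximation and Lagrangian controllability of the Navier--Stokes equations with no-slip walls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the incompressible Navier--Stokes equations with the no-slip condition in a smooth bounded domain of dimension two or three, driven by a force supported in an arbitrary open set. We prove that the fluid particles can be made to follow, approximately and at all times, any smooth incompressible motion that fixes the wall. The flow map is approximated uniformly on the whole domain and in $C^k$ on compact subsets. The time interval and the size of the initial velocity are arbitrary, and the controlled solution is smooth. This settles the approximate Lagrangian controllability problem of Glass and Horsin for no-slip viscous fluids. The proof rests on a quadratic space--time Runge theorem: every compactly supported solenoidal field is approximately the drift of remotely generated potential flows that are arbitrarily small on the wall.
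\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A fluid can be controlled with two different aims. One may prescribe its velocity at a final time, or one may prescribe where its particles go. The second problem is known as Lagrangian controllability. Approximate forms of it have been solved for perfect fluids, for stationary Stokes flows, and for viscous fluids that slip along the wall. In this article we solve it for viscous fluids that adhere to the wall. We control all the particles at once, throughout the time interval.

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded connected open set with smooth boundary $\Gamma$, let $\omega\subset\Omega$ be nonempty and open, and let $T>0$. We consider
\begin{equation}\label{NS}
\begin{cases}
\partial_tu-\Delta u+(u\cdot\nabla)u+\nabla p=f,\quad \dv u=0&\text{in }\Omega\times(0,T),\\
u=0&\text{on }\Gamma\times(0,T),\\
u(0)=u_0&\text{in }\Omega,
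\end{cases}
\end{equation}
with a control $f\in C_c^\infty(\omega\times(0,T);\R^d)$. Any other positive viscosity reduces to this one by scaling. We write $C^\infty_{c,\sigma}(\Omega)$ for the divergence-free test fields, $H$ and $V$ for their closures in $L^2$ and $H^1$, and $P$ for the orthogonal projection of $L^2$ onto $H$. The flow of a time-dependent vector field $X$ is denoted by $\Phi^X_t$. It equals the identity at the left endpoint of the time interval under consideration.

\subsection{Stokes drift and space--time approximation}
For an open set $O\subset\Omega$ and an interval $J=[t_0,T]$, we define the \emph{Runge sets}
\[
\Ru_O=\{P\xi:\xi\in C_c^\infty(O;\R^d)\},\qquad
\Ru_O(J)=\{P\xi:\xi\in C_c^\infty(O\times(t_0,T);\R^d)\}.
\]
An element of $\Ru_\omega(J)$ is a potential flow outside $\omega$. It solves the momentum equation with a force supported in $\omega$, and it is tangent to $\Gamma$, but it need not vanish there.

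The plan of the proof is as follows. When two such flows $U,U'$ oscillate rapidly and out of phase, the particles drift along the Lie bracket
\[
[U,U']=(U\cdot\nabla)U'-(U'\cdot\nabla)U.
\]
This is the Stokes drift. If $S$ is the total drift, the mean velocity $v$ formally solves the Craik--Leibovich system
\begin{equation}\label{CL}
\partial_tv-\Delta v+(\rot v)(v+S)+\nabla p=f,\qquad \dv v=0,\qquad v|_\Gamma=b,
\end{equation}
and the particles move with the mean velocity $v+S$. Here $(\rot v)_{ij}=\partial_jv_i-\partial_iv_j$, and $b$ is a slip velocity created by the oscillating boundary layer. Suppose that we want the particles to follow a field $W$. If we can arrange $S=W-v$ and $b=0$, they do so, and \eqref{CL} becomes a \emph{linear} equation for $v$, whose solution is smooth for all time.

We therefore need an essentially arbitrary drift, produced by oscillations so weak on the wall that their boundary layer is stable and $b$ is negligible. This is an approximation problem for products of solutions, in a topology that controls derivatives and traces.

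\subsection{Main results}
For a finite family $\bU=(U_\ell,U'_\ell)_{\ell=1}^L$ of pairs in $\Ru_\omega(J)$, we set
\[
S(\bU)=\sum_{\ell=1}^L[U_\ell,U'_\ell],\qquad
|\bU|_m^2=\sum_{\ell=1}^L\Big(\|U_\ell\|_{C^m(\Gamma\times J)}^2+\|U'_\ell\|_{C^m(\Gamma\times J)}^2\Big).
\]
Thus $|\bU|_m$ involves only the traces on the wall.

\begin{theorem}[Quadratic space--time Runge approximation]\label{thm:runge}
Let $S\in C_c^\infty(\Omega\times(t_0,T);\R^d)$ be divergence free, $m\in\N$, and $\kappa>0$. There are $U_0\in\Ru_\omega(J)$ and a finite family $\bU$ of pairs in $\Ru_\omega(J)$ such that
\[
\|S-U_0-S(\bU)\|_{C^m(\Ob\times J)}+\|U_0\|_{C^m(\Gamma\times J)}+|\bU|_m^2<\kappa .
\]
\end{theorem}

Theorem~\ref{thm:averaging} below justifies \eqref{CL} whenever $|\bU|_1$ is small, however large the oscillations are in the interior. Together the two theorems give our main result.

\begin{theorem}[Lagrangian controllability]\label{thm:main}
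Let $T>0$ and $u_0,u_1\in V$. Let $W\in C^\infty(\Ob\times[0,T];\R^d)$ be divergence free and vanish on $\Gamma$. Let $K\subset\Omega$ be a compact set, possibly empty, near which $u_0$ is smooth. For all $k\in\N$ and $\delta>0$ there is $f\in C_c^\infty(\omega\times(0,T);\R^d)$ such that the strong solution $u$ of \eqref{NS} exists on $[0,T]$, is smooth on $\Ob\times(0,T]$, and satisfies
\begin{equation}\label{eq:tracking}
\sup_{0\le t\le T}\Big(\|\Phi^u_t-\Phi^W_t\|_{C^0(\Ob)}+\|\Phi^u_t-\Phi^W_t\|_{C^k(K)}\Big)<\delta
\end{equation}
as well as $\|u(T)-u_1\|_{H^1(\Omega)}<\delta$.
\end{theorem}

There is no restriction on the topology of $\Omega$, on $T$, or on the size of the data. For instance, take $d=3$ and $W=0$. Whatever the initial velocity, a smooth force in $\omega$ then keeps the solution regular up to time $T$ and holds every particle within distance $\delta$ of its starting point. We make no claim about derivatives of the flow map at the wall, and the proof gives no bound on $f$.

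Glass and Horsin formulate the problem with boundary controls. A curve or surface has to be moved without leaving the domain through the controlled part of the boundary. Since \eqref{eq:tracking} holds at all times, this version follows.

\begin{corollary}[Transport by boundary controls]\label{cor:GH}
Let $\Sigma\subset\Gamma$ be nonempty and relatively open. Let $\gamma_0,\gamma_1\subset\Omega$ be smooth closed hypersurfaces with $\gamma_1=\Phi^W_T(\gamma_0)$ for some divergence-free $W\in C_c^\infty(\Omega\times[0,T];\R^d)$. Let $u_0\in V$ be smooth near $\gamma_0$. For all $k\in\N$ and $\delta>0$, the unforced Navier--Stokes equations have a solution
\[
u\in C([0,T];H^1(\Omega))\cap C^\infty(\Ob\times(0,T]),\qquad u(0)=u_0,\qquad u|_{\Gamma\setminus\Sigma}=0,
\]
such that $\Phi^u_t(\gamma_0)\subset\Omega$ for all $t\in[0,T]$ and $\|\Phi^u_T-\Phi^W_T\|_{C^k(\gamma_0)}<\delta$.
\end{corollary}

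The existence of $W$ is a purely geometric condition. It holds for homotopic smooth Jordan curves enclosing the same area \cite{GH10}, and for the boundaries of two smoothly embedded closed balls in $\Omega$ of the same volume; see \cite{GH12}.

\subsection{Relation to the controllability of incompressible fluids}
Glass and Horsin proved approximate Lagrangian controllability of curves and surfaces for the Euler equations \cite{GH10,GH12} and for the stationary Stokes system \cite{GH16}. Their proofs already use linear Runge theorems. The closest result to ours is that of Liao, Sueur, and Zhang \cite{LSZ}, who treat the three-dimensional Navier--Stokes equations in small time, in a simply connected domain with a Navier slip condition on the uncontrolled boundary. Nersesyan \cite{Ner} approximates the whole flow map on the torus, with a finite-dimensional force that acts everywhere. To our knowledge, the no-slip problem with localized controls was open, even for a single curve at the final time.

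The control of the velocity alone goes back to a question of Lions \cite{Lions}. We refer to \cite{FGIP} for local results, to \cite{CMS} for the Navier condition, and to \cite{CMSZ} for the no-slip condition with an additional small force acting in the whole domain. Our subject is the flow map. The statement about $u(T)$ in Theorem~\ref{thm:main} is a by-product of the linearity of the averaged equation.

Our approach to Theorem~\ref{thm:runge} comes from Zimmermann's work on nonlocal waves \cite{Zim}, which builds on the duality method of \cite{GSU}. To identify a nonlinear term, he proves Runge approximation in a topology that controls derivatives. The annihilating functionals are then rough and act on traces, so he treats them as sources of very weak solutions and applies unique continuation. The nonlinear identity is handled by two successive approximations, one in each factor. We follow this scheme for the pressure, which is the nonlocal part of \eqref{NS}. The local step, with a Kelvin transform and harmonic exponentials, adapts the solution of the linearized local Calder\'on problem by Dos Santos Ferreira, Kenig, Sj\"ostrand, and Uhlmann \cite{DKSU}.

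Tracking a path through Lie brackets of oscillating inputs is classical in finite dimensions \cite{Liu}, and Agrachev and Sarychev \cite{AS} brought fast oscillations into the control of fluids. The averaged equation \eqref{CL} is due to Craik and Leibovich \cite{CL}. The slip $b$ is the steady streaming of an oscillating boundary layer \cite{Riley}; see \cite{IM} for formal expansions in the scaling used here.

\subsection{Organization of the article}
Section~\ref{sec:forward} collects standard facts about strong solutions and flows. Theorem~\ref{thm:runge} is proved in Section~\ref{sec:runge}. Section~\ref{sec:osc} constructs the oscillating solutions and describes their particle paths. Section~\ref{sec:control} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:GH}. Appendix~\ref{app} contains an interior estimate.

\section{Forward theory and flow maps}\label{sec:forward}

\subsection{Notation}
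Shrinking $\omega$, we assume that it is a ball. We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the norm and inner product of $L^2(\Omega)$. For a matrix field $M$ we put $(\dv M)_i=\sum_j\partial_jM_{ij}$. This field is divergence free when $M$ is antisymmetric. Recall that $(u\cdot\nabla)u=(\rot u)u+\nabla|u|^2/2$.

The projection $P$ is bounded on $H^s(\Omega)$ for every $s\in\N$, and its kernel consists of gradients. The Stokes operator $A=-P\Delta$ has domain $V\cap H^2$ and satisfies $\|A^{1/2}r\|=\|\nabla r\|$ and $\|r\|_{H^2}\le C\|Ar\|$.

Fix $z\in C^\infty(\Ob)$, positive in $\Omega$ and equal to the distance to $\Gamma$ in a thin collar of $\Gamma$. In the collar, let $n=\nabla z$ and let $\pi$ be the nearest point projection onto $\Gamma$. Fix a cutoff $\chi$ supported in the collar and equal to $1$ near $\Gamma$. For a field $b$ on $\Gamma$ we put $Eb=\chi\,b\circ\pi$. If $b$ is tangent, then $Eb\cdot n=0$, and
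\begin{equation}\label{eq:lift}
\mathcal Xb=\dv\big(z\,(Eb\otimes n-n\otimes Eb)\big)
\end{equation}
is divergence free with trace $b$. We will use the Hardy and Sobolev inequalities
\begin{equation}\label{eq:hardy}
\|r/z\|\le C\|\nabla r\|,\qquad \big\||r|\,|\nabla r|\big\|\le C\|\nabla r\|^{3/2}\|Ar\|^{1/2},\qquad r\in V\cap H^2 .
\end{equation}

\subsection{Strong solutions}
All the evolution problems below have the form
\begin{equation}\label{eq:general}
\partial_tv-\Delta v+\varsigma(\rot v)v+\mathsf Lv+\nabla p=F,\qquad \dv v=0,\qquad v|_\Gamma=b .
\end{equation}
Here $\varsigma\in\{0,1\}$ and $\mathsf L$ is a first order differential operator in $x$. The coefficients of $\mathsf L$ and the data $F,b$ are smooth up to the boundary for $t\in J=[t_0,T]$. Moreover, $\int_\Gamma b\cdot n=0$, and $b=0$ for $t$ near $t_0$. A \emph{strong solution} is a solution in $C_tH^1\cap L^2_tH^2$.

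\begin{proposition}[Strong solutions]\label{prop:strong}
\leavevmode
\begin{enumerate}[(i)]
\item For every initial value in $V$, problem \eqref{eq:general} has a unique maximal strong solution. It is smooth up to $\Gamma$ for $t>t_0$ and can be continued as long as its $H^1$ norm stays bounded. If $\varsigma=0$, it exists on $J$.
\item Let $u$ be a strong solution of \eqref{NS} on $[0,t_*]$ with $f=0$. Then $u\in L^1(0,t_*;C^1(\Ob))$. If $u_0$ is smooth in an open set $O\subset\Omega$, every spatial derivative of $u$ is bounded on $O'\times(0,t_*)$ for $O'\Subset O$.
\end{enumerate}
\end{proposition}

These facts are classical; see \cite[Chapter~III]{Temam} and \cite{Heywood}. In (i) one subtracts a smooth divergence-free extension of $b$, and the lower order term $\mathsf L$ does not affect the usual proof. The first part of (ii) follows from the smoothing estimates $\|u(t)\|_{H^j}\le Ct^{(1-j)/2}$, $j=2,3$, which give $\|u(t)\|_{C^1}\le Ct^{-3/4}$. The second part is Serrin's bootstrap \cite{Serrin} for the localized vorticity equation, started from $u\in L^\infty_tL^6$.

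\subsection{Flow maps}
Gronwall's inequality, applied to the flow and its variational equations, gives the following. Let the trajectories of $X$ issued from a compact set $K$ remain in an open set $O$ for $t\in J$, and let $X\in L^1(J;C^{k+1}_{\mathrm{loc}}(O))$ with $k\ge1$. Then
\begin{equation}\label{eq:flows}
X_i\to X\text{ in }L^1(J;C^k_{\mathrm{loc}}(O))\quad\Longrightarrow\quad
\sup_{t\in J}\|\Phi^{X_i}_t-\Phi^X_t\|_{C^k(K)}\to0 .
\end{equation}
Likewise, for fields in $L^1(J;C^1(\Ob))$ that are tangent to $\Gamma$, convergence in $L^1(J;C^0(\Ob))$ implies uniform convergence of the flows.

\section{Quadratic Runge approximation}\label{sec:runge}

\subsection{Very weak solutions and unique continuation}
A distribution on $\R^d$ supported in $\Ob$ acts on $C^\infty(\Ob)$ through any smooth extension \cite[Theorem~2.3.3]{Hor}. Such a functional may act on derivatives and on traces. For a vector-valued one, we solve the Helmholtz decomposition by transposition.

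\begin{lemma}[Enlarging the control set]\label{lem:ucp}
Let $O$ be a connected open set with $\omega\subset O\subset\Omega$. Let $\mu$ be a vector-valued distribution supported in $\Ob$, with $\rot\mu=0$ in $O$. If $\mu$ vanishes on $\Ru_\omega$, then it vanishes on $\Ru_O$.
\end{lemma}

\begin{proof}
Define a distribution $w$ on $O$ by $w(\xi)=\mu(P\xi)$. Since $P$ annihilates gradients, $\dv w=0$. Since $P$ fixes $\dv M$ for antisymmetric $M\in C_c^\infty(O)$, we have $\rot w=\rot\mu=0$. Hence $w$ is harmonic. It vanishes in $\omega$, and therefore in $O$.
\end{proof}

\subsection{Approximation in space}
In this subsection $m$ is fixed and $|U|_\Gamma=\|U\|_{C^m(\Gamma)}$. For $X\in C^\infty(\Ob;\R^d)$ let
\[
\mathfrak p(X)=\inf\Big\{\Big\|X-U_0-\sum_\ell[U_\ell,U'_\ell]\Big\|_{C^m(\Ob)}+|U_0|_\Gamma+\sum_\ell\big(|U_\ell|_\Gamma^2+|U'_\ell|_\Gamma^2\big)\Big\},
\]
where the infimum runs over all finite families $U_0,U_\ell,U'_\ell\in\Ru_\omega$.

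\begin{proposition}\label{prop:runge}
We have $\mathfrak p(S)=0$ for every $S\in C^\infty_{c,\sigma}(\Omega)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Duality.} Joining families shows that $\mathfrak p$ is subadditive. Rescaling the fields and exchanging $U_\ell$ with $U_\ell'$ shows that it is absolutely homogeneous. Thus $\mathfrak p$ is a seminorm, and $\mathfrak p\le\|\cdot\|_{C^m(\Ob)}$. By the Hahn--Banach theorem there is a linear functional $\mu$ with $\mu(S)=\mathfrak p(S)$ and $|\mu|\le\mathfrak p$. It is a distribution of order at most $m$ supported in $\Ob$, and
\begin{equation}\label{eq:mu}
|\mu(U)|\le|U|_\Gamma,\qquad |\mu([U,U'])|\le2|U|_\Gamma|U'|_\Gamma,\qquad U,U'\in\Ru_\omega .
\end{equation}
For the second bound, replace $(U,U')$ by $(sU,U'/s)$ and optimize in $s>0$.

Let $M=\rot\mu$, computed in $\R^d$, and put
\[
\mathcal B(U,U')=\sum_{i,j}M_{ij}(U_iU'_j).
\]
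For divergence-free fields, $[U,U']=\dv(U'\otimes U-U\otimes U')$, so $\mu([U,U'])=\mathcal B(U,U')$. By the first bound in \eqref{eq:mu}, $\mu$ vanishes on $C^\infty_{c,\sigma}(\omega)$. Hence $M=0$ in $\omega$. Let $O$ be the connected component of $\Omega\setminus\supp M$ that contains $\omega$.

\smallskip
\emph{Step 2: Two successive approximations.} We claim that
\begin{equation}\label{eq:BO}
|\mathcal B(U,U')|\le2|U|_\Gamma|U'|_\Gamma\qquad\text{for all }U,U'\in\Ru_O .
\end{equation}
Fix $U'\in\Ru_\omega$. By \eqref{eq:mu} and the Hahn--Banach theorem, there is a functional $\nu$ on $C^m(\Gamma;\R^d)$, of norm at most $2|U'|_\Gamma$, such that $\mathcal B(U,U')=\nu(U|_\Gamma)$ for $U\in\Ru_\omega$. The distribution $U\mapsto\mathcal B(U,U')-\nu(U|_\Gamma)$ is supported in $\Ob\setminus O$. By Lemma~\ref{lem:ucp} it vanishes on $\Ru_O$. This proves \eqref{eq:BO} for $U\in\Ru_O$ and $U'\in\Ru_\omega$. Now fix $U\in\Ru_O$ and repeat the argument in the second variable. With a larger constant, \eqref{eq:BO} extends to complex linear combinations.

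\smallskip
\emph{Step 3: Harmonic exponentials.} Suppose that $O\ne\Omega$. Then $\partial O\cap\Omega$ is nonempty and contained in $\supp M$. Choosing a center in $O$ close to this set, we find an open ball $B\subset O$ with $\overline B\subset\Omega$ whose boundary meets $\supp M$. After a similarity, which only changes constants, $B$ is the unit ball and $e_1\in\supp M$. Put $y=x/|x|^2$. Then $|y|\le1$ on $\Ob\setminus B$, and $|y|\le1-2c$ on $\Gamma$ for some $c\in(0,1/2)$. Since $M$ is supported in the smooth compact domain $\Ob\setminus B$, the form $\mathcal B$ is bounded for the norm of $C^{m+1}(\Ob\setminus B)$.

For $\zeta\in\C^d$ with $\zeta\cdot\zeta=0$, the Kelvin transform
\[
h_\zeta(x)=|x|^{2-d}e^{\zeta\cdot y}
\]
is harmonic in $\R^d\setminus\{0\}$. We have $\nabla(h_\zeta-h_0)=O(|x|^{-d})$ at infinity, so this field has zero flux through $\Gamma$. Let $w_\zeta$ be the harmonic function in $\Omega$ with mean zero and $\partial_nw_\zeta=\partial_n(h_\zeta-h_0)$ on $\Gamma$. Let $\psi\in C^\infty(\Ob)$ agree with $h_\zeta-h_0-w_\zeta$ for $|x|\ge1/2$. Then $\Delta\psi\in C_c^\infty(B)$ has integral zero, so $\Delta\psi=-\dv\xi$ for some $\xi\in C_c^\infty(B;\C^d)$. The field $U_\zeta=\xi+\nabla\psi$ equals $P\xi$. It therefore lies in the complex span of $\Ru_O$, and
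\[
U_\zeta=\nabla h_\zeta-\nabla(h_0+w_\zeta)\qquad\text{on }\Ob\setminus B .
\]

Let $\lambda\to+\infty$, and write $\lesssim$ for inequalities that hold up to a constant and a fixed power of $\lambda$. Assume that
\begin{equation}\label{eq:zeta}
\zeta\cdot\zeta=0,\qquad |\zeta|=O(\lambda),\qquad\re\zeta=\tfrac\lambda2e_1+O(1).
\end{equation}
Each derivative of $h_\zeta$ is then $\lesssim e^{\lambda/2}$ on $\Ob\setminus B$ and $\lesssim e^{\lambda(1/2-c)}$ on $\Gamma$. Elliptic regularity for $w_\zeta$ gives
\[
|U_\zeta|_\Gamma+\|U_\zeta-\nabla h_\zeta\|_{C^{m+1}(\Ob\setminus B)}\lesssim e^{\lambda(1/2-c)} .
\]
If $\eta$ also satisfies \eqref{eq:zeta}, we deduce from \eqref{eq:BO} that
\begin{equation}\label{eq:decay}
|\mathcal B(\nabla h_\zeta,\nabla h_\eta)|\lesssim e^{\lambda(1-c)} .
\end{equation}

\smallskip
\emph{Step 4: The support of $M$.} Let $g=\dv M$. Since $M$ is antisymmetric,
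\[
2\mathcal B(\nabla h_\zeta,\nabla h_\eta)=g(h_\zeta\nabla h_\eta-h_\eta\nabla h_\zeta)
=\sum_l(\eta_l-\zeta_l)\,g\big(|x|^{4-2d}e^{(\zeta+\eta)\cdot y}\nabla y_l\big).
\]
Write $\sum_ig_i\,dx_i=\sum_la_l\,dy_l$. The $a_l$ are compactly supported distributions in the variable $y$. We have $dx=|x|^{2d}dy$, and the symmetric Jacobian matrices satisfy $\partial x/\partial y=|x|^4\,\partial y/\partial x$. With $\widehat a_l(\theta)=a_l(e^{\theta\cdot y})$, the last identity therefore reads
\begin{equation}\label{eq:laplace}
2\mathcal B(\nabla h_\zeta,\nabla h_\eta)=(\eta-\zeta)\cdot\widehat a(\zeta+\eta).
\end{equation}

Fix $l\ge2$ and a real vector $\theta'\perp e_1$. For large $\lambda$ put
\[
\theta=\lambda e_1+\ii\theta',\qquad e=e_l-\frac{\theta_l}\lambda e_1,\qquad
\beta=\Big(\frac{\theta\cdot\theta}{e\cdot e}\Big)^{1/2}.
\]
Then $e\cdot\theta=0$, and $\beta=\lambda+O(1/\lambda)$ is real. Hence $\zeta=(\theta-\ii\beta e)/2$ and $\eta=(\theta+\ii\beta e)/2$ satisfy \eqref{eq:zeta}. By \eqref{eq:decay} and \eqref{eq:laplace}, the distribution $F_{1l}=\partial_1a_l-\partial_la_1$ obeys
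\[
|\widehat F_{1l}(\lambda e_1+\ii\theta')|=\lambda\,|e\cdot\widehat a(\theta)|\lesssim e^{\lambda(1-c)} .
\]
As a function of $\lambda\in\C$, the transform $\widehat F_{1l}(\lambda e_1+\ii\theta')$ is entire, of exponential type, and polynomially bounded on the imaginary axis. The Phragm\'en--Lindel\"of principle in the two right quadrants bounds it by a polynomial times $e^{(1-c)\re\lambda}$ for $\re\lambda\ge0$. By the Paley--Wiener--Schwartz theorem \cite[Theorem~7.3.1]{Hor}, the partial Fourier transform of $F_{1l}$ at the frequency $-\theta'$ is supported in $\{y_1\le1-c\}$. Since $\theta'$ is arbitrary, $F_{1l}=0$ in $\{y_1>1-c\}$.

If $d=3$, the remaining component $F_{23}=\partial_2a_3-\partial_3a_2$ satisfies $\partial_1F_{23}=\partial_2F_{13}-\partial_3F_{12}=0$ in this half-space. It has compact support, so it vanishes there too. Thus the form $\sum_ig_i\,dx_i$ is closed near $x=e_1$. But $g=\Delta\mu-\nabla\dv\mu$, so $\Delta M=\rot g=0$ near $e_1$. As $M=0$ in $B$, analyticity gives $M=0$ near $e_1$. This contradicts $e_1\in\supp M$. Hence $O=\Omega$.

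\smallskip
\emph{Step 5: Conclusion.} We now know that $\rot\mu=0$ in $\Omega$. By the first bound in \eqref{eq:mu}, there is a continuous functional $\nu$ on $C^m(\Gamma;\R^d)$ with $\mu(U)=\nu(U|_\Gamma)$ for $U\in\Ru_\omega$. Lemma~\ref{lem:ucp} extends this identity to $\Ru_\Omega$. Since $S=PS\in\Ru_\Omega$ and $S|_\Gamma=0$, we obtain $\mathfrak p(S)=\mu(S)=0$.
\end{proof}

\subsection{Approximation in space--time}
\begin{proof}[Proof of Theorem~\ref{thm:runge}]
Expand $S$ in a Fourier series in time and multiply by a time cutoff. This approximates $S$ in $C^m$ by finite sums of fields $\eta(t)S_0(x)$ with $\eta\in C_c^\infty((t_0,T))$ and $S_0\in C^\infty_{c,\sigma}(\Omega)$. Families can be joined, so it suffices to treat one such field. Take $U_0,U_\ell,U'_\ell$ from Proposition~\ref{prop:runge} for $S_0$, and let $\widetilde\eta\in C_c^\infty((t_0,T))$ equal $1$ on $\supp\eta$. Then
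\[
\eta U_0+\sum_\ell[\eta U_\ell,\widetilde\eta U'_\ell]=\eta\Big(U_0+\sum_\ell[U_\ell,U'_\ell]\Big).
\]
The three quantities to be made small increase by a factor that depends only on $\eta$, $\widetilde\eta$, and $m$.
\end{proof}

\section{Oscillating controls}\label{sec:osc}

In this section we show that smooth solutions of \eqref{CL} describe the particle paths of no-slip Navier--Stokes flows.

\begin{theorem}[Averaging]\label{thm:averaging}
There are $\kappa_0,C_0>0$, depending only on $\Omega$, with the following properties. To each finite family $\bU$ of pairs in $\Ru_\omega(J)$ corresponds a smooth tangent field $b(\bU)$ on $\Gamma\times J$, vanishing for $t$ near $t_0$ and $T$, with
\begin{equation}\label{eq:slip}
\|b(\bU)\|_{C^3(\Gamma\times J)}\le C_0|\bU|_4^2 .
\end{equation}
Suppose that $|\bU|_1\le\kappa_0$ and that $v\in C^\infty(\Ob\times J)$ solves \eqref{CL} with $S=S(\bU)$, $b=b(\bU)$, and $f\in C_c^\infty(\omega\times(t_0,T))$. Let $k\in\N$. For small $\eps>0$ there are smooth no-slip solutions $u_\eps$ of the Navier--Stokes equations on $\Ob\times J$, with forces $f_\eps\in C_c^\infty(\omega\times(t_0,T))$, such that, as $\eps\to0$:
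\begin{enumerate}[(i)]
\item $u_\eps=v$ for $t$ near $t_0$, and $u_\eps(T)\to v(T)$ in $H^1(\Omega)$;
\item $\sup_{t\in J}\|\Phi_t^{u_\eps}-\Phi_t^{v+S}\|_{C^k(K)}\to0$ for every compact $K\subset\Omega$;
\item for every $X\in C^\infty(\Ob\times J;\R^d)$ tangent to $\Gamma$,
\[
\limsup_{\eps\to0}\,\sup_{t\in J}\|\Phi_t^{u_\eps}-\Phi_t^X\|_{C^0(\Ob)}
\le e^{\int_J\Lip X\,dt}\int_J\big(\|v+S-X\|_{C^0(\Ob)}+C_0|\bU|_1^2\big)\,dt .
\]
\end{enumerate}
\end{theorem}

The proof occupies the rest of the section. Constants denoted by $C$ may depend on $\bU$, $v$, and $k$, but not on $\eps$.

\subsection{Profiles}
We use the fast variables $\tau=t/\eps^2$ and $Z=z/\eps$. An \emph{interior profile} is a trigonometric polynomial in $\tau$ with coefficients in $C^\infty(\Ob\times J)$. A \emph{layer profile} is a finite sum of terms $I(x,t,\tau)Z^se^{-\alpha Z}$, where $I$ is an interior profile supported in $\supp\chi$, $s\in\N_0$, and $\re\alpha>0$. For a profile $Y$ we put
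\[
Y^\eps(x,t)=Y(x,t,t/\eps^2,z(x)/\eps).
\]
We write $\av Y$ for the mean in $\tau$, $Y^\sharp=Y-\av Y$, and $\partial_\tau^{-1}Y^\sharp$ for the primitive with mean zero. When applied to profiles, $\partial_t$, $\nabla$, and $\Delta$ act at fixed $\tau$ and $Z$. The notation $O(\eps^s)$ stands for a function bounded by $C\eps^s$ on $\Ob\times J$, each spatial derivative of which obeys such a bound on compact subsets of $\Omega$.

We need two elementary operations. First, let $Y$ be a layer profile with $Y\cdot n=0$, and set
\[
\widetilde Y=-\int_Z^\infty Y\,dZ',\qquad \cK Y=\dv(\widetilde Y\otimes n-n\otimes\widetilde Y).
\]
Then
\begin{equation}\label{eq:K}
(Y+\eps\cK Y)^\eps=\eps\dv\big[(\widetilde Y\otimes n-n\otimes\widetilde Y)^\eps\big]
\end{equation}
is divergence free. The same holds with $\tau$ frozen, so $\cK Y|_{Z=0}$ has zero flux through $\Gamma$ for all $t$ and $\tau$.

Second, let $G$ be a layer profile and let $g$ be an interior profile with mean zero, supported in $\supp\chi$. Solving an ordinary differential equation for each Fourier mode, we find a unique layer profile $Y$ with
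\begin{equation}\label{eq:heat}
(\partial_\tau-\partial_Z^2)Y=G,\qquad Y^\sharp|_{Z=0}=g .
\end{equation}
If $G$ and $g$ are orthogonal to $n$, then so is $Y$. The mean of $Y$ cannot be prescribed at $Z=0$, since
\begin{equation}\label{eq:mean}
\av Y=-\int_Z^\infty(Z'-Z)\av G\,dZ' .
\end{equation}

\subsection{The expansion}
Put $\sigma_\ell=4^\ell$ and $\mathsf U_\ell=U_\ell-\ii U'_\ell$. The leading profiles are
\begin{equation}\label{eq:leading}
I_0=\re\sum_\ell\sqrt{2\sigma_\ell}\,e^{\ii\sigma_\ell\tau}\mathsf U_\ell,\qquad
Y_0=-\re\sum_\ell\sqrt{2\sigma_\ell}\,e^{\ii\sigma_\ell\tau-\sqrt{\ii\sigma_\ell}\,Z}E(\mathsf U_\ell|_\Gamma),
\end{equation}
with the principal square root. We have $I_0=P\xi_0$ for an interior profile $\xi_0$ compactly supported in $\omega\times(t_0,T)$. Let $\Xi=\partial_\tau^{-1}I_0$. Since the frequencies are distinct,
\begin{equation}\label{eq:drift}
\av{(\Xi\cdot\nabla)I_0}=-\av{(I_0\cdot\nabla)\Xi}=S(\bU)=S.
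\end{equation}

\begin{lemma}[The vortex force]\label{lem:vortex}
Let $w$ be a smooth field independent of $\tau$, and let $y=-P((\rot w)\Xi)$. Then $P\av{(\rot y)I_0}=P((\rot w)S)$.
\end{lemma}

\begin{proof}
Regard $w$ as a one-form. Modulo gradients, $(\rot w)X$ is the Lie derivative $\mathcal L_Xw$, and $\mathcal L_X$ maps gradients to gradients. So $(\rot y)I_0$ equals $-\mathcal L_{I_0}\mathcal L_\Xi w$ modulo gradients. Since $\partial_\tau(\mathcal L_\Xi\mathcal L_\Xi w)$ has mean zero, \eqref{eq:drift} gives
\[
-\av{\mathcal L_{I_0}\mathcal L_\Xi w}=\tfrac12\av{\mathcal L_\Xi\mathcal L_{I_0}w-\mathcal L_{I_0}\mathcal L_\Xi w}=\tfrac12\mathcal L_{\av{[\Xi,I_0]}}w=\mathcal L_Sw.\qedhere
\]
\end{proof}

We look for a formal solution $I+B$, with a layer pressure $\sum_j\eps^{j-2}p_j^\eps$, in the form
\[
I=\sum_{j\ge0}\eps^{j-1}I_j^\eps,\qquad B=\sum_{j\ge0}\eps^{j-1}B_j^\eps,\qquad B_j=Y_j+\cK Y_{j-1}.
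\]
The $I_j$ are divergence-free interior profiles. The $Y_j$ and $p_j$ are layer profiles, with $Y_j\cdot n=0$ and $p_0=0$. Profiles with negative index are zero. The no-slip condition reads
\begin{equation}\label{eq:BC}
I_j+B_j=0\qquad\text{for }x\in\Gamma,\ Z=0 .
\end{equation}

Consider first the interior expression $(\partial_t-\Delta)I+(\rot I)I$. Modulo gradients, the terms in which $\partial_t-\Delta$ or $\rot$ falls on $I_0^\eps$ add up to
\begin{equation}\label{eq:control}
\eps^{-1}\big((\partial_t-\Delta)(\xi_0^\eps)+(\rot\xi_0^\eps)I\big).
\end{equation}
This field is supported in $\omega$ and will be part of the control. We require the other terms to equal $f$ modulo gradients. At order $\eps^{j-3}$, $j\ge1$, this means
\begin{equation}\label{eq:int}
P(\partial_\tau I_j+F_j)=0,\qquad
F_j=(\partial_t-\Delta)I_{j-2}+\sum_{\substack{a+c=j-1\\ a\ge1}}(\rot I_a)I_c-\delta_{j3}f,
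\end{equation}
where the first term of $F_j$ is omitted for $j\le2$.

The terms containing the layer are $(\partial_t-\Delta)B+((I+B)\cdot\nabla)B+(B\cdot\nabla)I$ and the gradient of the layer pressure. In the collar write $I_a\cdot n=(I_a\cdot n)\circ\pi+z\gamma_a$, with $\gamma_a$ smooth. Given \eqref{eq:BC}, we have $(I+B)\cdot n=\sum_{a\ge0}\eps^aw_a^\eps$, where
\[
w_a=n\cdot\cK Y_a-(n\cdot\cK Y_a)|_{Z=0}\circ\pi+Z\gamma_a .
\]
Note that $w_a$ depends only on $I_a$ and $Y_a$. At order $\eps^{j-3}$ we obtain
\begin{equation}\label{eq:layer}
(\partial_\tau-\partial_Z^2)Y_j+n\,\partial_Zp_j=G_j,
\end{equation}
where
\begin{align*}
G_j={}&-(\partial_\tau-\partial_Z^2)\cK Y_{j-1}+(2n\cdot\nabla+\Delta z)\partial_ZB_{j-1}-(\partial_t-\Delta)B_{j-2}-\nabla p_{j-1}\\
&-\sum_{a+c=j-1}\Big(((I_a+B_a)\cdot\nabla)B_c+(B_a\cdot\nabla)I_c+w_a\partial_ZB_c\Big).
\end{align*}
Thus $G_j$ is a layer profile determined by the profiles of index less than $j$. The profiles \eqref{eq:leading} satisfy \eqref{eq:BC} and \eqref{eq:layer} for $j=0$.

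We can now define the slip. Put $\mathcal D=(I_0+Y_0)\cdot\nabla+w_0\partial_Z$ and $\Xi'=\partial_\tau^{-1}Y_0$. The terms in the first line of the formula for $G_1$ have mean zero, so
\[
\av{G_1}=-\av{\mathcal DY_0+(Y_0\cdot\nabla)I_0}.
\]
The mean $\av{B_1}=\av{Y_1}$ is given by \eqref{eq:mean} with $G=G_1-(G_1\cdot n)n$. It depends only on $\bU$. We set
\[
b(\bU)=-\av{B_1}\big|_{x\in\Gamma,\,Z=0},\qquad
\Lambda=\av{B_1}-\av{\mathcal D\Xi'+(Y_0\cdot\nabla)\Xi}.
\]
The layer profile $\Lambda$ will be the additional drift of the particles near the wall.

\begin{lemma}[Wall terms]\label{lem:wall}
There is $C_0$, depending only on $\Omega$, such that \eqref{eq:slip} holds and
\[
\sup_{x\in\Gamma,\,t,\,Z}|\Lambda|\le C_0|\bU|_1^2,\qquad \sup_{x,t,\tau,Z} Z^2|\partial_ZY_0|\le C_0|\bU|_1 .
\]
\end{lemma}

\begin{proof}
Let $x\in\Gamma$. Since $I_0$ is tangent and divergence free, $\gamma_0=-\dv_\Gamma I_0$ there. Moreover, $Y_0\cdot\nabla$ is a tangential derivative. Hence every factor in the products defining $\av{G_1}$ and $\Lambda-\av{B_1}$ is a sum of a fixed number of expressions
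\[
\re\sum_\ell\sigma_\ell^{s/2}e^{\ii\sigma_\ell\tau}\phi(\sqrt{\sigma_\ell}Z)\,D\mathsf U_\ell .
\]
Here $D$ is a differential operator on $\Gamma$ of order at most one, and $\phi(Z)$ is $1$, $Z$, or $e^{-\sqrt{\ii}Z}$. Neither depends on $\bU$. The exponent $s$ equals $1$ for $I_0$ and $Y_0$, and $-1$ for $\Xi$ and $\Xi'$, and it is unchanged by differentiation in $x$. It equals $0$ for $w_0$ and $\partial_Z\Xi'$, and $2$ for $\partial_ZY_0$.

Each product has an exponentially decaying factor, and only the terms with equal frequencies contribute to its mean. In $\av{G_1}$ the two exponents add up to $2$, and the resulting factor $\sigma_\ell$ is cancelled by the integration in \eqref{eq:mean}. In $\Lambda-\av{B_1}$ they add up to $0$. Therefore, on $\Gamma$, both $\av{B_1}$ and $\Lambda$ are sums over $\ell$ of quadratic forms in $U_\ell$, $U'_\ell$, and their first tangential derivatives. The coefficients of these forms are independent of $t$ and bounded in every $C^m(\Gamma)$, uniformly in $\ell$ and $Z$. This proves \eqref{eq:slip} and the bound for $\Lambda$.

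Finally,
\[
Z^2|\partial_ZY_0|\le\sqrt2\,\max_\ell\|E(\mathsf U_\ell|_\Gamma)\|_{L^\infty}\sum_{\ell\ge1}(2^\ell Z)^2e^{-2^\ell Z/\sqrt2},
\]
and the last sum is bounded uniformly in $Z\ge0$.
\end{proof}

\begin{lemma}[Construction of the profiles]\label{lem:profiles}
Let $v$ be as in Theorem~\ref{thm:averaging}. There are profiles satisfying \eqref{eq:BC}, \eqref{eq:int}, and \eqref{eq:layer} for all $j\ge1$, with $\av{I_1}=v$. For $t$ near $t_0$, $I_1=v$ and all the other profiles vanish. For $t$ near $T$, the layer profiles and the $I_j^\sharp$ vanish.
\end{lemma}

\begin{proof}
We write $I_j=v_j+y_j+\nabla q_j$, where $v_j=\av{I_j}$, the function $q_j$ is harmonic with $\av{q_j}=0$, and
\begin{equation}\label{eq:y}
y_j=-\partial_\tau^{-1}PF_j^\sharp .
\end{equation}
Then \eqref{eq:int} reduces to $P\av{F_j}=0$. We have $F_1=0$, hence $y_1=0$ and $F_2=(\rot v_1)I_0$. So this condition holds automatically for $j=1,2$.

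Suppose that the profiles of index less than $j$ are known. They determine $y_j$ and $G_j$. We find $q_j$ from the Neumann condition
\[
\partial_nq_j=-n\cdot(\cK Y_{j-1})^\sharp|_{Z=0},
\]
whose right-hand side has integral zero. The trace $g_j$ of $y_j+\nabla q_j+(\cK Y_{j-1})^\sharp|_{Z=0}$ on $\Gamma$ is then tangent. Let $p_j=-\int_Z^\infty G_j\cdot n\,dZ'$, and let $Y_j$ solve \eqref{eq:heat} with $G=G_j-(G_j\cdot n)n$ and $g=-Eg_j$. This gives \eqref{eq:layer} and the oscillating part of \eqref{eq:BC}.

It remains to find a divergence-free $v_j$ with
\begin{equation}\label{eq:vj}
P\av{F_{j+2}}=0,\qquad v_j|_\Gamma=-\av{B_j}|_{Z=0}.
\end{equation}
The boundary value has zero flux. The profile $I_{j+1}$ enters $\av{F_{j+2}}$ only through $\av{(\rot y_{j+1})I_0}$. By \eqref{eq:y}, $y_{j+1}$ is the sum of $-P((\rot v_j)\Xi)$ and terms that are already known. We may therefore apply Lemma~\ref{lem:vortex}. For $j=1$, problem \eqref{eq:vj} is exactly \eqref{CL} with $b=b(\bU)$, and we take $v_1=v$. For $j\ge2$ the equation in \eqref{eq:vj} becomes
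\[
\partial_tv_j-\Delta v_j+(\rot v_j)(v+S)+(\rot v)v_j+\nabla p=\text{a known smooth field}.
\]
We solve this linear problem with $v_j(t_0)=0$ by Proposition~\ref{prop:strong}. By induction its data vanish near $t_0$. Hence $v_j$ vanishes there and is smooth on $\Ob\times J$. The assertions about the other profiles near $t_0$ and $T$ also follow by induction, since $I_0$ and $Y_0$ vanish there and all the other operations are local in $t$.
\end{proof}

\subsection{Stability of the expansion}
Let $N=k+3$. Solving the stationary Stokes system, we find a divergence-free interior profile $\widehat I$ with trace $-\cK Y_{N+2}|_{Z=0}$. From now on,
\[
I=\sum_{j=0}^{N+2}\eps^{j-1}I_j^\eps+\eps^{N+2}\widehat I^\eps,\qquad
\ua=I+\sum_{j=0}^{N+2}\eps^{j-1}(Y_j+\eps\cK Y_j)^\eps ,
\]
and $f_\eps$ is the sum of $f$ and \eqref{eq:control}. The field $\ua$ is divergence free and vanishes on $\Gamma$. It equals $v$ near $t_0$, and $\ua(T)\to v(T)$ in $C^1(\Ob)$. By Lemma~\ref{lem:profiles}, all the terms of order less than $\eps^N$ in the equation cancel. Thus, for a suitable pressure,
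\begin{equation}\label{eq:residual}
\partial_t\ua-\Delta\ua+(\ua\cdot\nabla)\ua+\nabla p=f_\eps+R,\qquad R=O(\eps^N).
\end{equation}
Since $z=\eps Z$, Lemma~\ref{lem:wall} gives
\begin{equation}\label{eq:bounds}
|\ua|+z|\nabla\ua|\le\frac C\eps,\qquad
|\nabla\ua-\eps^{-1}\nabla I_0^\eps|\le C+\frac{C_0\kappa_0+C\eps}{z^2}.
\end{equation}

Let $u_\eps$ be the maximal strong no-slip solution with force $f_\eps$ and $u_\eps(t_0)=v(t_0)$. By uniqueness it equals $v$ near $t_0$, so it is smooth.

\begin{proposition}[Remainder estimates]\label{prop:remainder}
Let $\kappa_0$ be sufficiently small in terms of $\Omega$. For small $\eps$, the solution $u_\eps$ exists on $J$, and $r=u_\eps-\ua$ tends to zero in $C(J;V)\cap L^2(J;H^2(\Omega))$ and in $L^\infty(J;C^k_{\mathrm{loc}}(\Omega))$.
\end{proposition}

\begin{proof}
\emph{Step 1: The energy inequality.} We have $r(t_0)=0$ and
\begin{equation}\label{eq:r}
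\partial_tr+Ar+P\big((r\cdot\nabla)r\big)=PF,\qquad F=-(\ua\cdot\nabla)r-(r\cdot\nabla)\ua-R .
\end{equation}
By \eqref{eq:bounds} and Hardy's inequality,
\begin{equation}\label{eq:F}
\|F\|\le C\eps^{-1}\|\nabla r\|+\|R\| .
\end{equation}
We work on the maximal interval on which $\|\nabla r\|\le1$. Let $\mathsf D_0$ and $\mathsf D_1$ be the symmetric parts of $\nabla I_0^\eps$ and $\nabla\Xi^\eps$. Test \eqref{eq:r} with $r$. If $\kappa_0$ is small in terms of $C_0$ and the Hardy constant, the second bound in \eqref{eq:bounds} yields
\begin{equation}\label{eq:energy}
\frac12\frac d{dt}\|r\|^2+\frac34\|\nabla r\|^2\le-\frac1\eps(r,\mathsf D_0r)+C\|r\|^2+\|R\|^2 .
\end{equation}

\smallskip
\emph{Step 2: A modified energy.} The first term on the right is large but oscillates in time. To remove it, let $\Pi$ be the spectral projection of $A$ onto $[0,\eps^{-2}]$. The operators $1-\Pi$ and $\eps A^{1/2}\Pi$ are bounded by $1$ on $H$ and tend strongly to zero. Hence they tend to zero uniformly on compact sets. By Rellich's theorem there is $\vartheta=\vartheta(\eps)\to0$ such that
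\begin{equation}\label{eq:theta}
\|(1-\Pi)Pw\|+\eps\|\nabla\Pi Pw\|\le\vartheta\|w\|_{H^1},\qquad w\in H^1(\Omega;\R^d).
\end{equation}
Put
\[
\mathcal E=\tfrac12\|r\|^2+\eps(\Pi r,\mathsf D_1\Pi r),\qquad \varphi=\Pi P(\mathsf D_1\Pi r).
\]
For small $\eps$ we have $\frac14\|r\|^2\le\mathcal E\le\|r\|^2$. Since $\partial_\tau\Xi=I_0$,
\[
\frac d{dt}\,\eps(\Pi r,\mathsf D_1\Pi r)\le\frac1\eps(\Pi r,\mathsf D_0\Pi r)+2\eps(\partial_tr,\varphi)+C\eps\|r\|^2 .
\]
Using $\|(1-\Pi)r\|\le\eps\|\nabla r\|$ and \eqref{eq:theta}, we get
\[
\frac1\eps\big|(r,\mathsf D_0r)-(\Pi r,\mathsf D_0\Pi r)\big|
=\frac1\eps\big|\big((1-\Pi)r,(1-\Pi)P\mathsf D_0(r+\Pi r)\big)\big|\le C\vartheta\|\nabla r\|^2 .
\]
Moreover, $\|\varphi\|\le C\|r\|$ and $\eps\|\nabla\varphi\|\le C\vartheta\|\nabla r\|$. So \eqref{eq:r} and \eqref{eq:F} give
\begin{align*}
\eps|(\partial_tr,\varphi)|&\le C\big(\|\nabla r\|+\|\nabla r\|^2\big)\,\eps\|\nabla\varphi\|+\eps\|F\|\|\varphi\|\\
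&\le C\vartheta\|\nabla r\|^2+C\|\nabla r\|\|r\|+C\|R\|\|r\| .
\end{align*}
Combining these bounds with \eqref{eq:energy}, we find $\mathcal E'+\frac12\|\nabla r\|^2\le C\mathcal E+C\eps^{2N}$ for small $\eps$. Therefore
\begin{equation}\label{eq:L2}
\sup_t\|r\|^2+\int\|\nabla r\|^2dt\le C\eps^{2N}.
\end{equation}

\smallskip
\emph{Step 3: Higher norms.} Testing \eqref{eq:r} with $Ar$ and using \eqref{eq:hardy} and \eqref{eq:F}, we obtain
\[
\frac d{dt}\|\nabla r\|^2+\|Ar\|^2\le C\eps^{-2}\|\nabla r\|^2+C\|\nabla r\|^6+C\eps^{2N}.
\]
We integrate in time and use \eqref{eq:L2} and $\|\nabla r\|\le1$ to get
\[
\sup_t\|\nabla r\|^2+\int\|Ar\|^2dt\le C\eps^{2N-2}.
\]
For small $\eps$, the norm $\|\nabla r\|$ thus never reaches $1$, and the solution exists on $J$.

Finally, we use the interior norms $e_l$ of Appendix~\ref{app}. For $O\Subset\Omega$ we have $\|F\|_{L^2(J;H^l(O))}\le C\eps^{-1}e_l(r;O)+C\eps^N$. Starting from \eqref{eq:L2}, Lemma~\ref{lem:interior} gives by induction $e_l(r;O)\le C\eps^{N-l}$ for all $l\le k+2$ and all $O\Subset\Omega$. Since $H^{k+2}_{\mathrm{loc}}\subset C^k_{\mathrm{loc}}$, the proof is complete.
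\end{proof}

\subsection{Particle paths}
\begin{proof}[End of the proof of Theorem~\ref{thm:averaging}]
Estimate \eqref{eq:slip} and assertion (i) follow from Lemma~\ref{lem:wall} and Proposition~\ref{prop:remainder}. If $Y$ is the sum of an interior profile and a layer profile, then
\[
(\partial_t+\ua\cdot\nabla)Y^\eps=\eps^{-2}(\partial_\tau Y)^\eps+\eps^{-1}(\mathcal DY)^\eps+O(1).
\]
Put $Q=I_1+B_1-\mathcal D(\Xi+\Xi')$. By \eqref{eq:drift}, $\av Q=v+S+\Lambda$. Define
\[
\Theta(x,t)=x-\eps(\Xi+\Xi')^\eps-\eps^2(\partial_\tau^{-1}Q^\sharp)^\eps .
\]
Then $\Theta=x+O(\eps)$, $\Theta(x,t_0)=x$, and $\nabla\Theta$ is bounded on $\Ob\times J$ uniformly in $\eps$. The preceding formula gives
\begin{equation}\label{eq:Theta}
X_\eps:=(\partial_t+u_\eps\cdot\nabla)\Theta=v+S+\Lambda^\eps+(r\cdot\nabla)\Theta+O(\eps),
\end{equation}
and along the particle paths
\begin{equation}\label{eq:paths}
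\Theta(\Phi^{u_\eps}_t(x),t)=x+\int_{t_0}^tX_\eps(\Phi^{u_\eps}_s(x),s)\,ds .
\end{equation}

Replacing $x$ by $\pi(x)$ in the first argument of $\Lambda$ changes $\Lambda^\eps$ by at most $C\eps$. Hence $|\Lambda^\eps|\le C_0|\bU|_1^2+C\eps$ by Lemma~\ref{lem:wall}. Also $r\to0$ in $L^2(J;C^0(\Ob))$. Assertion (iii) now follows from \eqref{eq:Theta}, \eqref{eq:paths}, and Gronwall's inequality.

The field $v+S$ is tangent to $\Gamma$, so its trajectories issued from $K$ remain in an open set $O\Subset\Omega$. Near $\overline O$, the maps $\Theta(\cdot,t)$ converge to the identity with all derivatives, uniformly in $t$. They are therefore invertible there for small $\eps$. By \eqref{eq:paths}, $\Theta(\cdot,t)\circ\Phi^{u_\eps}_t$ is the flow of $X_\eps\circ\Theta^{-1}$ as long as it stays in $O$. This field converges to $v+S$ in $L^1(J;C^k_{\mathrm{loc}}(O))$. Thus \eqref{eq:flows} gives (ii).
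\end{proof}

\section{Lagrangian controllability}\label{sec:control}

\subsection{Interior controls}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: Modification of the target near $0$ and $T$.} Let $u^0$ be the local strong solution of \eqref{NS} with $f=0$. For small $t_0>0$, choose smooth functions $\theta_1,\theta_2\colon[0,T]\to[0,1]$ such that
\begin{align*}
&\theta_1=1\text{ on }[0,2t_0],&&\supp\theta_1\subset[0,3t_0),\\
&\theta_2=1\text{ on }[3t_0,T-2t_0],&&\supp\theta_2\subset(2t_0,T-t_0).
\end{align*}
Set $X=\theta_1u^0+\theta_2W$. By Proposition~\ref{prop:strong}(ii), $\Phi^X_t$ is close to the identity in $C^0(\Ob)$ and in $C^k$ near $K$ for $t\le3t_0$. Together with \eqref{eq:flows}, this shows that $\Phi^X\to\Phi^W$ in the norm of \eqref{eq:tracking} as $t_0\to0$. Fix $t_0$ so that the error is less than $\delta/2$.

We use no control on $[0,t_0]$, where $X=u^0$. The map $\Phi^{u^0}_{t_0}$ is smooth near $K$; let $K_1\subset\Omega$ be the image of $K$. From now on all flows start at $t_0$. It suffices to find solutions on $J=[t_0,T]$, equal to $u^0$ near $t_0$ and with $\|u(T)-u_1\|_{H^1}<\delta$, whose flows approximate $\Phi^X$ arbitrarily well in $C^0(\Ob)$ and $C^k(K_1)$, uniformly in time.

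\smallskip
\emph{Step 2: The linear problem.} For $f\in C_c^\infty(\omega\times(T-t_0,T))$, let $v$ solve
\begin{equation}\label{eq:linear}
\partial_tv-\Delta v+(\rot v)X+\nabla p=f,\quad\dv v=0,\quad v|_\Gamma=0,\quad v(t_0)=u^0(t_0).
\end{equation}
The solution exists on $J$. It equals $u^0$ on $[t_0,2t_0]$, so it is smooth on $\Ob\times J$.

On $(T-t_0,T)$, equation \eqref{eq:linear} is the Stokes system. We recall why its final states are dense in $V$. Suppose that $\varphi\in V'$ annihilates $\int e^{-(T-t)A}Pf\,dt$ for all such $f$. Then the Stokes solution $\psi(s)=e^{-sA}\varphi$ vanishes in $\omega\times(0,t_0)$. Its pressure is harmonic in $\Omega$ and spatially constant in $\omega$, hence in $\Omega$. Thus $\psi$ solves the heat equation and is analytic in $x$. So $\psi=0$, and $\varphi=0$. We may therefore fix $f$ with $\|v(T)-u_1\|_{H^1}<\delta/2$.

The field $v$ solves \eqref{CL} with $b=0$ and with the drift
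\[
S_*=X-v,
\]
which is smooth, divergence free, and zero on $\Gamma$.

\smallskip
\emph{Step 3: Approximation of the drift.} Let $O\Subset\Omega$ be an open set containing the trajectories of $X$ issued from $K_1$. Fix a thin open collar of $\Gamma$ in $\Omega$, disjoint from $\overline O$. For small $\eta$ let $\chi_\eta$ vanish near $\Gamma$, equal $1$ for $z\ge\eta$, and satisfy $0\le\chi_\eta\le1$ and $|\nabla\chi_\eta|\le C/\eta$. The function $\nabla\chi_\eta\cdot S_*$ has integral zero on each component of the collar. It is uniformly bounded and supported in $\{z\le\eta\}$, so it tends to zero in $L^4$, uniformly in $t$.

Let $\mathsf B$ be the Bogovski\u{\i} operator of these components \cite[Section~III.3]{Galdi}. It is a linear right inverse of the divergence on functions with integral zero, preserves test functions, and is bounded from $L^4$ to $W^{1,4}_0\subset C^0$. The fields
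\begin{equation}\label{eq:cutoff}
\chi_\eta S_*-\mathsf B(\nabla\chi_\eta\cdot S_*)
\end{equation}
are smooth, divergence free, compactly supported in $\Omega$, and equal to $S_*$ on $O$. They converge uniformly to $S_*$.

We multiply these fields by cutoffs in time and apply Theorem~\ref{thm:runge} with $m=k+4$. This gives fields $U_0^i=P\xi^i\in\Ru_\omega(J)$ and families $\bU^i$, $i\in\N$, with two properties. First,
\[
\|U^i_0\|_{C^4(\Gamma\times J)}+|\bU^i|_4\to0 .
\]
Second, with respect to the spatial norm $\|\cdot\|_{C^0(\Ob)}+\|\cdot\|_{C^{k+1}(\overline O)}$, the fields $S_i=U_0^i+S(\bU^i)$ are bounded in $L^\infty(J)$ and converge to $S_*$ in $L^2(J)$. By \eqref{eq:slip}, the tangent fields $b_i=b(\bU^i)-U^i_0|_\Gamma$ tend to zero in $C^3(\Gamma\times J)$.

\smallskip
\emph{Step 4: Stability of the averaged system.} Let $v_i$ be the maximal strong solution of \eqref{CL} with data $S_i,b_i,f$ and $v_i(t_0)=u^0(t_0)$. It equals $u^0$ near $t_0$ and is therefore smooth. The lifts $\beta_i=\mathcal Xb_i$ from \eqref{eq:lift} tend to zero in $C^2(\Ob\times J)$. The difference $r=v_i-v-\beta_i$ takes values in $V$, vanishes at $t_0$, and solves
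\[
\partial_tr-\Delta r+(\rot r)(r+v+\beta_i+S_i)+(\rot(v+\beta_i))r+\nabla p=R_i,
\]
where
\[
R_i=-(\partial_t-\Delta)\beta_i-(\rot\beta_i)(v+\beta_i+S_i)-(\rot v)(\beta_i+S_i-S_*)
\]
tends to zero in $L^2(\Omega\times J)$. Testing with $Ar$ gives
\[
\frac d{dt}\|\nabla r\|^2+\|Ar\|^2\le C\big(\|\nabla r\|^2+\|\nabla r\|^6+\|R_i\|^2\big),
\]
with $C$ independent of $i$. For large $i$, the solution $v_i$ thus exists on $J$, and $v_i\to v$ in $C(J;H^1)\cap L^2(J;H^2)$. Next apply Lemma~\ref{lem:interior} to $\rho=v_i-v$, with
\[
F=-(\rot\rho)(v+S_i)-(\rot v)(\rho+S_i-S_*).
\]
By induction, $e_l(\rho;O')\to0$ for all $l\le k+2$ and $O'\Subset O$. Consequently
\begin{equation}\label{eq:conv}
v_i+S_i\to X\qquad\text{in }L^1(J;C^0(\Ob))\text{ and in }L^1(J;C^k_{\mathrm{loc}}(O)).
\end{equation}

\smallskip
\emph{Step 5: Return to the Navier--Stokes equations.} The field $\widetilde v_i=v_i+U^i_0$ satisfies $\widetilde v_i+S(\bU^i)=v_i+S_i$. It solves \eqref{CL} with drift $S(\bU^i)$, boundary value $b(\bU^i)$, and force
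\[
f+(\partial_t-\Delta)\xi^i+(\rot\xi^i)(v_i+S_i)\in C_c^\infty(\omega\times(t_0,T)).
\]
It agrees with $v_i$ near $t_0$ and $T$. For large $i$ we have $|\bU^i|_1\le\kappa_0$, so Theorem~\ref{thm:averaging} provides smooth no-slip solutions $u_{i,\eps}$ equal to $u^0$ near $t_0$. By its three assertions, \eqref{eq:conv}, and \eqref{eq:flows}, the quantity
\[
\sup_{t\in J}\Big(\|\Phi_t^{u_{i,\eps}}-\Phi^X_t\|_{C^0(\Ob)}+\|\Phi_t^{u_{i,\eps}}-\Phi^X_t\|_{C^k(K_1)}\Big)+\|u_{i,\eps}(T)-v(T)\|_{H^1}
\]
has an upper limit as $\eps\to0$ that tends to zero as $i\to\infty$. Choosing first $i$ large and then $\eps$ small completes the proof.
\end{proof}

\begin{remark}[Motions that slide along the wall]
Particles on a no-slip wall do not move, so the condition $W|_\Gamma=0$ is necessary for the uniform part of \eqref{eq:tracking}. If $W$ is only tangent to $\Gamma$, the construction \eqref{eq:cutoff} replaces it by a compactly supported divergence-free field with the same flow near $K$. All the other conclusions of Theorem~\ref{thm:main} therefore remain true.
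\end{remark}

\subsection{Boundary controls}
\begin{proof}[Proof of Corollary~\ref{cor:GH}]
Push a small part of $\Sigma$ outward to obtain a smooth bounded domain $\widetilde\Omega\supset\Omega$ with $\Gamma\setminus\Sigma\subset\partial\widetilde\Omega$, and take a ball $\omega\subset\widetilde\Omega\setminus\Ob$. Extend $u_0$ and $W$ by zero. We may assume that $\delta$ is less than the distance from $\bigcup_t\Phi^W_t(\gamma_0)$ to $\Gamma$. Apply Theorem~\ref{thm:main} in $\widetilde\Omega$ with $K=\gamma_0$ and restrict the solution to $\Omega$. The force vanishes there, and \eqref{eq:tracking} keeps $\Phi^u_t(\gamma_0)$ inside $\Omega$.
\end{proof}

The same proof allows $u_0$ to be nonzero on $\Sigma$, provided that it has a divergence-free extension in $H^1_0(\widetilde\Omega)$ for some such domain $\widetilde\Omega$.

\appendix
\section{An interior estimate}\label{app}

For an open set $O\subset\Omega$ and $l\in\N_0$, put
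\[
e_l(\rho;O)=\|\rho\|_{L^\infty(J;H^l(O))}+\|\rho\|_{L^2(J;H^{l+1}(O))}.
\]

\begin{lemma}\label{lem:interior}
Let $O'\Subset O\subset\Omega$ be open, and let $\rho$ be a smooth divergence-free solution of
\[
\partial_t\rho-\Delta\rho+(\rot\rho)\rho+\nabla p=F\quad\text{in }O\times J,\qquad\rho(t_0)=0 .
\]
If $\|\rho\|_{L^2(J;L^\infty(O))}+e_l(\rho;O)\le1$, then
\[
e_{l+1}(\rho;O')\le C\big(e_l(\rho;O)+\|F\|_{L^2(J;H^l(O))}\big),
\]
where $C$ depends only on $l$, $O$, $O'$, and $J$.
\end{lemma}

\begin{proof}
The vorticity $\varpi=\rot\rho$ solves $\partial_t\varpi-\Delta\varpi=\rot(F-\varpi\rho)$. Let $\phi\in C_c^\infty(O)$ equal $1$ near $\overline{O'}$, and put $h=\sum_{|\alpha|\le l}\|\phi\,\partial^\alpha\varpi\|^2$. All the norms below are taken over $O$. Testing the differentiated equation with $\phi^2\partial^\alpha\varpi$ gives
\[
h'+\sum_{|\alpha|\le l}\|\phi\nabla\partial^\alpha\varpi\|^2\le C\Big(\|\rho\|_{H^{l+1}}^2+\|F\|_{H^l}^2+\sum_{|\alpha|\le l}\|\phi\,\partial^\alpha(\varpi\rho)\|^2\Big).
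\]
In the Leibniz expansion of $\phi\,\partial^\alpha(\varpi\rho)$, the term with no derivative on $\rho$ has norm at most $\|\rho\|_{L^\infty}h^{1/2}$. In every other term, $\varpi$ carries a derivative $\partial^\beta$ with $|\beta|\le l-1$. By the embedding $H^1\subset L^4$, such a term is bounded by
\[
\|\phi\,\partial^\beta\varpi\|_{L^4}\|\partial^{\alpha-\beta}\rho\|_{L^4(\supp\phi)}\le C\big(h^{1/2}+\|\rho\|_{H^l}\big)\|\rho\|_{H^{l+1}} .
\]
Since $\|\rho\|_{H^l}\le1$, we obtain
\[
h'+\sum_{|\alpha|\le l}\|\phi\nabla\partial^\alpha\varpi\|^2\le C\big(\|\rho\|_{L^\infty}^2+\|\rho\|_{H^{l+1}}^2\big)h+C\big(\|\rho\|_{H^{l+1}}^2+\|F\|_{H^l}^2\big).
\]
Gronwall's inequality bounds $\varpi$ in $L^\infty H^l\cap L^2H^{l+1}$ near $\overline{O'}$ by the asserted quantity. Interior elliptic regularity for $\Delta\rho=\dv\varpi$ completes the proof.
\end{proof}

\end{document}
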